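\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{setting}{Problem Setting}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\sinc}{sinc}

\title{Moment Matching and Sandwiching Degree for Gaussian Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
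\maketitle

\begin{abstract}
We study distributions that share their first $D$ moments with a standard
Gaussian, and ask how far they can move the probability of an intersection of
$m$ halfspaces. We determine the answer up to a power of $\log D$. First, in
every dimension, the probability moves by at most
$\log^2 m/D+\sqrt{\log m/D}$ times such a power. Second, both terms are
necessary. By duality, the Gaussian sandwiching degree of these polytopes is
$\widetilde\Theta(\log^2 m/\varepsilon+\log m/\varepsilon^2)$. The previous
upper bound was $\widetilde O(m^3/\varepsilon^4)$. Finally, the lower bound
shows that sandwiching a polytope is almost quadratically more expensive than
approximating it, and that $(\log m)^{2-o(1)}$-wise independence is needed to
fool polytopes on the hypercube.
\end{abstract}

\section{Introduction}

Testable learning and derandomization both replace a Gaussian by a distribution
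about which little is known beyond its low-degree moments. The substitute may be
discrete, so it need not have a density relative to the Gaussian. We would still
like it to give nearly the right probability to every set in some class. The
usual certificate is a pair of \emph{sandwiching polynomials}, one above and one
below the indicator of the set, whose Gaussian means are close
\citep{bazzi,gkk}. Their degree is the number of moments that must be matched.

For polytopes with $m$ facets this degree has been poorly understood. Ordinary
approximation in mean, to a fixed accuracy, needs only degree $O(\log m)$
\citep{kos}. The best sandwiching polynomials have degree $\widetilde O(m^3)$
\citep{ksv}, and we know of no lower bound beyond those inherited from ordinary
approximation. \citet{ksv} point out this exponential gap, which enters the
exponent of the running time of the corresponding learning algorithms.

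In this paper we close the gap. Neither of the two bounds is the truth: at fixed
accuracy, the sandwiching degree is $(\log m)^{2+o(1)}$.

\subsection{Summary of the Paper}

Sections \ref{sec:setup} and \ref{sec:sandwich} define the worst-case bias of
moment matching and recall its dual description by polynomials. We then prove
two results.

First, Section \ref{sec:upper} bounds the bias from above. Any two distributions
with Gaussian moments admit a \emph{signed} coupling under which each linear
function moves by about $D^{-1/2}$. A union bound over the facets would lose too
much. We instead identify the violated facet at successively finer scales, and
pay only for the local Gaussian width of the facets that are nearly active.

Second, Section \ref{sec:lower} gives a matching lower bound. A Gaussian
restricted to a well-chosen lattice has almost the right moments, yet it misses
most small caps of a large ball. A polytope can cut these caps off.

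The main text contains statements and proof sketches. Complete proofs are in the
Appendix.

\subsection{Related work}

\textbf{Sandwiching polynomials.}
\citet{dgjsv} obtained degree $\widetilde O(\varepsilon^{-2})$ for one
halfspace. For intersections of $m$ halfspaces at fixed accuracy, \citet{gowz}
obtained degree polynomial in $m$. The closest earlier result is that of
\citet{ksv}, who use a multivariate Jackson theorem to get degree
$\widetilde O(m^3/\varepsilon^4)$ under the Gaussian. This is also the bound
used in the recent work of \citet{dikm}. Pseudorandom generators for polytopes
with seed length polylogarithmic in $m$ are known \citep{hkm,ost}, but they use
more structure than matching moments. For lower bounds on ordinary
approximation, see \citet{hssv}.

\textbf{Localized kernels.}
Our coupling is a smooth cutoff in the Hermite degree, written as an average over
a random time. Deducing spatial decay from commutator bounds is standard in
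mathematical physics \citep{ct,hastings}, and the law of the random time is a
finite version of the product of \citet{ingham}. A recent preprint on Gaussian
polynomial threshold functions \citep{ptf} also works with polynomial weights of
bounded norm and a random time with controlled moments. We use no result from it.

\textbf{Gaussian geometry and lattices.}
Our multiscale argument combines chaining \citep{dudley} with the rectangle
decompositions of communication complexity \citep{kn}. It relies on an inequality
for the Wills functional \citep{mcmullen,vitale}, whose meaning for coding is
developed by \citet{mourtada}. Our boundary estimates extend the outward prism
argument of Nazarov \citep[see][]{kos,cck} from facets to ridges. The lower bound
uses the familiar fact that a lattice with no short dual vectors carries a good
imitation of the Gaussian \citep{mr}.

\section{Problem Setup}\label{sec:setup}

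Let $\gamma$ be the standard Gaussian measure on $\R^n$. An \emph{$m$-polytope}
is an intersection of at most $m$ closed halfspaces. It need not be bounded. We
want to compare $\gamma(K)$ with $\mu(K)$, where $K$ is an $m$-polytope and $\mu$
is known only through its moments.

\begin{setting}[Testable Learning]
A learner receives data whose covariates are claimed to be Gaussian. It may
reject the data, but it must output a good classifier whenever it accepts
\citep{rv}. It can check the moments of the empirical distribution $\mu$, and
needs that check to control every polytope at once.
\end{setting}

\begin{setting}[Derandomization]
An algorithm estimates the Gaussian volume of the feasible region of $m$ linear
constraints. To save randomness it samples from a distribution $\mu$ whose
coordinates are only $D$-wise independent Gaussians.
\end{setting}

\subsection{Worst-Case Bias}

\begin{definition*}[Moment matching]
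$\M_D$ is the set of Borel probability measures $\mu$ on $\R^n$ under which every
polynomial $p$ of degree at most $D$ is integrable and satisfies
$\int p\,d\mu=\int p\,d\gamma$.
\end{definition*}

\begin{definition*}[Worst-case bias]
$\bias(m,D)$ is the supremum of $|\mu(K)-\gamma(K)|$ over all dimensions $n$, all
$m$-polytopes $K\subseteq\R^n$ and all $\mu\in\M_D$.
\end{definition*}

The bias is nondecreasing in $m$ and nonincreasing in $D$.

\subsection{Notation}

Logarithms are natural and $|\cdot|$ is the Euclidean norm. The letters $c,C$
denote positive absolute constants that may change between occurrences. The
vectors $Y,G,G',G_1,G_2,\dots$ are independent with law $\gamma$, and $\varphi$
is the standard Gaussian density in the relevant dimension. The notation
$\widetilde\Theta(A)$ hides powers of $\log A$.

\section{Sandwiching Polynomials}\label{sec:sandwich}

\subsection{Dual Formulation}

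We use the classical duality for moment problems \citep{isii}; see also
\citet{km} and \citet{gkk}. For every bounded Borel function $f$,
\begin{equation}\label{eq:duality}
\sup_{\mu\in\M_D}\int f\,d\mu
=\inf\Big\{\int p\,d\gamma:\ p\ge f\text{ on }\R^n,\ \deg p\le D\Big\}.
\end{equation}
The hypothesis of that theorem is that the prescribed moment vector is interior
to the cone of moment vectors. This holds here because no nonzero nonnegative
polynomial has Gaussian mean zero.

\begin{definition*}[Sandwiching degree]
$\deg(m,\varepsilon)$ is the least $D$ such that every $m$-polytope $K$, in every
dimension, admits polynomials $p_-\le\one_K\le p_+$ of degree at most $D$ with
$\int(p_+-p_-)\,d\gamma\le\varepsilon$.
\end{definition*}

If $\deg(m,\varepsilon)\le D$, then $\bias(m,D)\le\varepsilon$. Conversely, if
$\bias(m,D)<\varepsilon/2$, then \eqref{eq:duality} with $f=\pm\one_K$ gives
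$\deg(m,\varepsilon)\le D$.

\subsection{Our Contributions}

We determine the sandwiching degree jointly in both parameters.

\begin{theorem}\label{thm:degree}
There is an absolute constant $\varepsilon_0>0$ such that for all $m\ge2$ and
$0<\varepsilon\le\varepsilon_0$,
\[
\frac{cA}{(\log A)^2}\le\deg(m,\varepsilon)\le CA(\log A)^{16},
\qquad\text{where}\quad
A=\frac{\log^2m}{\varepsilon}+\frac{\log m}{\varepsilon^2}.
\]
\end{theorem}

This follows by solving for $D$ in Theorems \ref{thm:upper} and \ref{thm:lower}
below. The two sides differ by a power of $\log\log m+\log(1/\varepsilon)$. We
have not determined that remaining factor.

\section{An Upper Bound on the Bias}\label{sec:upper}

\subsection{A Signed Coupling}

Write $K=\{F\le0\}$, where $F(x)=\max_i(\ip{a_i}{x}-b_i)$ and $|a_i|=1$. Given
$\mu,\nu\in\M_D$, we construct a signed measure $\Pi$ on $\R^n\times\R^n$ with
marginals $\mu$ and $\nu$. It gives exponentially small mass to any rectangle
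$S\times T$ whose sides are separated by a slab much wider than $D^{-1/2}$. We
want to show that it gives small mass to the pairs $(x,y)$ with $x$ safely inside
$K$ and $y$ outside.

Because $\Pi$ is signed, covering these pairs by rectangles is not enough: we
need an exact decomposition. Its cost depends on how sharply $F$ bends near $x$.
To measure this, define for any convex function $F$
\begin{equation}\label{eq:sym}
F_\eta(x,g)\coloneqq\frac{F(x+\eta g)+F(x-\eta g)}{2},\qquad
V_F(x)\coloneqq\text{the smallest median of }F_\delta(x,G).
\end{equation}
The scale $\delta$, fixed in Appendix \ref{app:coupling}, is roughly
$\sqrt{\log m/D}$. Convexity gives
\begin{equation}\label{eq:convex}
F_{2\eta}-F\ge2(F_\eta-F)\ge0.
\end{equation}

\subsection{The Bound}

\begin{theorem}\label{thm:upper}
For all $m,D\ge2$,
\[
\bias(m,D)\le C(\log D)^8\left(\frac{\log^2m}{D}+\sqrt{\frac{\log m}{D}}\right).
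\]
\end{theorem}

\textbf{Proof Sketch.} Appendices \ref{app:coupling}--\ref{app:upper} contain the
details. The decomposition of $\Pi$ yields the comparison
\[
\mu(V_F\le s-\tau)\le\nu(F\le s)+O(1/D),\qquad\tau\approx D^{-1/2},
\]
for all $\mu,\nu\in\M_D$ and all $s$. Next, a computation on the ridges of the
polytope shows that replacing $F$ by $V_F$ changes a Gaussian probability by only
about $\delta^2\log m+\delta$. It remains to rule out that $\mu$ concentrates on
sharp corners, where $V_F$ is much larger than $F$. For this we exchange the two
measures and apply the comparison to a random function $Z$ built from
$F_{2\delta}$. This shows that $V_F$ and $Z$ have nearly the same law under
$\mu$. By \eqref{eq:convex}, $Z-V_F$ dominates $V_F-F$, so the corners carry
little mass.

\begin{remark}[Testable Learning]
The polynomials $p_+$ and $1-p_-$ are nonnegative with mean at most $2$. By
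hypercontractivity their $L^2(\gamma)$ norms are at most $2\cdot3^D$, so their
coefficients have absolute sum $(nD)^{O(D)}$. The moment-matching tester of
\citet{gkk} therefore testably learns $m$-polytopes to excess error
$O(\varepsilon)$ in time $(nD)^{O(D)}$, with $D=\deg(m,\varepsilon)$. For fixed
$\varepsilon$, this is quasi-polynomial in $n$ and $m$.
\end{remark}

\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For all $m,D\ge2$,
\[
\bias(m,D)\ge
c\min\left\{1,\ \frac{\log^2m}{D\log^2D}+\sqrt{\frac{\log m}{D}}\right\}.
\]
\end{theorem}

\textbf{Proof Sketch.} Appendix \ref{app:lower} contains the details. On the
line, a lattice of spacing $D^{-1/2}$ nearly matches $D$ moments. It changes a
tail probability $1/m$ by a relative amount $\sqrt{\log m/D}$, and a product of
$m$ copies turns this into an absolute error. In dimension $d$, we remove from
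the ball of radius $2\sqrt d$ the small caps that contain no lattice point. This
increases the Gaussian measure of the complement by a relative amount $d^2/D$. A
product of $e^{O(d)}$ copies has at most $D^d$ facets, so we can take
$d\approx\log m/\log D$.

The lower bound passes to the hypercube.

\begin{corollary}\label{cor:cube}
For all $m,D\ge2$ there are a dimension $n$, a $D$-wise independent distribution
of uniform signs on $\{-1,1\}^n$, and an $m$-polytope whose probability under
this distribution exceeds its uniform probability by at least the bound of
Theorem \ref{thm:lower}, with a smaller constant $c$.
\end{corollary}

\begin{remark}[Other Distributions]
Our upper bound is specific to the Gaussian. We do not prove that
$(\log m)^{2+o(1)}$-wise independence is sufficient on the hypercube.
\end{remark}

\clearpage
\appendix

\noindent\textbf{CONTENTS}
\begin{enumerate}
\item[A] The signed coupling
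\item[B] The comparison inequality
\item[C] Gaussian boundary estimates
\item[D] Proof of Theorem \ref{thm:upper}
\item[E] Proof of Theorem \ref{thm:lower} and Corollary \ref{cor:cube}
\end{enumerate}

\section{The signed coupling}\label{app:coupling}

\subsection{Fixing the parameters}

Throughout Appendices \ref{app:coupling}--\ref{app:upper}, set
\begin{gather*}
k=\lfloor D/4\rfloor,\qquad \ell=\log k,\qquad L=\log(mk),\qquad
B=10\sqrt L,\qquad Q=\lceil2\ell\rceil,\\
\lambda=\frac{500\,\ell}{\sqrt k},\qquad j_0=\lceil4\ell^2\rceil,\qquad
\delta=144BQ\lambda,\qquad \tau=6Q\lambda j_0 .
\end{gather*}
We may assume that $k$ exceeds a large absolute constant and that
$L\le\sqrt k/\ell^3$. Otherwise the bound in Theorem \ref{thm:upper} is at least
$1$ for a suitable $C$. Then
\begin{equation}\label{eq:sizes}
\delta\asymp\ell^2\sqrt{L/k},\qquad\tau\asymp\ell^4/\sqrt k,\qquad
\delta B\le C/\ell,\qquad B\le10k^{1/4}.
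\end{equation}

Let $p\in[5L,6L]$ be an even integer, so $p\le D$. For $\mu\in\M_D$, Markov's
inequality gives $\mu(|\ip ax|>B|a|)\le(p/B^2)^{p/2}\le e^{-5L}$. Hence, for any
set $\mathcal A$ of at most $e^{4L}$ vectors,
\begin{equation}\label{eq:tail}
\mu\big(|\ip ax|\le B|a|\text{ for all }a\in\mathcal A\big)\ge1-1/k.
\end{equation}

\subsection{Decay across a slab}

\begin{lemma}\label{lem:coupling}
There is a polynomial $\Lambda(x,y)$, of degree at most $k$ in each argument,
with the following properties. For $\mu,\nu\in\M_D$, the signed measure
$d\Pi=\Lambda\,d\mu\,d\nu$ has marginals $\mu$ and $\nu$. For all Borel sets
$S,T$, the bound
\begin{equation}\label{eq:decay}
|\Pi(S\times T)|\le e^{-j}\sqrt{\mu(S)\nu(T)}
\end{equation}
holds with $j=0$. It holds with an integer $1\le j\le k$ whenever some unit
vector $a$ satisfies $\ip a{y-x}\ge j\lambda$ for all $x\in S$ and $y\in T$.
\end{lemma}

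\begin{proof}
\emph{The random time.} Let $H=\sum_{q=1}^{k+1}1/q\le2\ell$ and
$\sinc z=(\sin z)/z$. Let $W$ have density proportional to
\[
\psi(w)=\prod_{q=1}^{k+1}\sinc^2\Big(\frac{w}{2qH}\Big).
\]
The $q$th factor has Fourier support $[-1/(qH),1/(qH)]$. So the real function
$\chi(t)=\E e^{itW}$ vanishes for $|t|\ge1$. On $[-H,H]$ we have
$\psi\ge1-\sum_q1/(12q^2)\ge1/2$, so $\int\psi\ge H$. Fix $1\le j\le k$ and put
$w_0=2(j+1)H$. The first $j+1$ factors give $\psi(w)\le(w_0/|w|)^{2j+2}$, so
\[
\E|W|^j\le w_0^j+\frac2H\cdot\frac{w_0^{j+1}}{j+1}=5w_0^j\le(20jH)^j .
\]
By Minkowski's inequality,
\begin{equation}\label{eq:moments}
\E(j+4|W|)^j\le(81jH)^j\le\big(j\lambda\sqrt k/e\big)^j.
\end{equation}

\emph{The kernel.} With $h_\alpha$ the orthonormal Hermite polynomials, define
\[
\Lambda(x,y)=\sum_{|\alpha|\le k}\chi(|\alpha|/k)\,h_\alpha(x)h_\alpha(y).
\]
Since $4k\le D$, the $h_\alpha$ with $|\alpha|\le2k$ are orthonormal in
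$L^2(\mu)$ and in $L^2(\nu)$. As $\chi(0)=1$, this gives the marginals. As
$|\chi|\le1$, Bessel's inequality gives \eqref{eq:decay} for $j=0$.

\emph{Commutators.} The kernel $\Lambda_j(x,y)=\ip a{x-y}^j\Lambda(x,y)$ has
degree at most $2k$ in each argument. We claim that
\begin{equation}\label{eq:commutator}
\Big|\iint f(x)g(y)\Lambda_j(x,y)\,d\mu(x)\,d\nu(y)\Big|
\le(j\lambda/e)^j\,\|f\|_{L^2(\mu)}\|g\|_{L^2(\nu)}.
\end{equation}
By Bessel's inequality it suffices to bound the operator norm of the matrix of
Hermite coefficients of $\Lambda_j$. We may therefore work in $L^2(\gamma)$, on
polynomials of degree at most $2k$.

Let $U_th_\alpha=e^{it|\alpha|}h_\alpha$, so that $\Lambda$ is the kernel of
$\E U_{W/k}$. Let $\partial$ be the derivative in direction $a$, and let
$\mathsf X=\partial+\partial^*$ be multiplication by $\ip ax$. Then $\Lambda_j$
is the kernel of $\E\,\mathrm{ad}^j(U_{W/k})$, where
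$\mathrm{ad}(\cdot)=[\mathsf X,\cdot\,]$. The operator $\partial$ lowers the
Hermite degree by one, and $[\partial,\partial^*]=1$. Hence
\[
\mathsf R\coloneqq U_t^{-1}\mathsf XU_t-\mathsf X
=(e^{it}-1)\partial+(e^{-it}-1)\partial^*,\qquad
[\mathsf X,\mathsf R]=\sigma\coloneqq-2i\sin t .
\]
For a polynomial $P$, it follows that
$\mathrm{ad}(U_tP(\mathsf R))=U_t(\mathsf RP(\mathsf R)+\sigma P'(\mathsf R))$.
Thus $\mathrm{ad}^j(U_t)=U_tP_j(\mathsf R)$, where
\[
P_j(z)=\Big(z+\sigma\frac d{dz}\Big)^j1=\E(z+\sqrt\sigma\,\xi)^j,
\qquad\xi\sim N(0,1).
\]
This is a polynomial in $z$ and $\sigma$ with nonnegative coefficients. On
polynomials of degree less than $3k$, both $\partial$ and $\partial^*$ have norm
at most $\sqrt{3k}$. So on polynomials of degree at most $2k$, with $t=W/k$,
\[
\|\mathrm{ad}^j(U_t)\|\le\Big(2|t|\sqrt{3k}+\sqrt{2j|t|}\Big)^j
\le k^{-j/2}(j+4|W|)^j .
\]
Together with \eqref{eq:moments}, this proves \eqref{eq:commutator}.

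\emph{Separated sets.} Assume $S$ and $T$ are nonempty and put $u=j\lambda$.
Choose $s$ with $\ip ax\le s$ on $S$ and $\ip ay\ge s+u$ on $T$. On $S\times T$,
\[
\ip a{y-x}^{-j}=\int_0^\infty\frac{t^{j-1}e^{-tu}}{(j-1)!}\,
e^{-t(s-\ip ax)}\,e^{-t(\ip ay-s-u)}\,dt .
\]
The last two factors are functions of $x$ alone and of $y$ alone, each bounded by
$1$. The first factor integrates to $u^{-j}$. Multiplying by $\Lambda_j$ and
applying \eqref{eq:commutator} for each $t$ gives \eqref{eq:decay}.
\end{proof}

\section{The comparison inequality}\label{app:comparison}

Call $F$ \emph{admissible} if $F=\max_{i\le N}f_i$, where
$f_i(x)=\ip{a_i}x-b_i$, $|a_i|\le1$ and $N\le e^{2L}$. For a nonempty set of
indices $I$, let $w(I)=\E\max_{i\in I}\ip{a_i}G$ be its Gaussian width.

\begin{prop}\label{prop:comparison}
If $F$ is admissible, $\mu,\nu\in\M_D$ and $s\in\R$, then
\[
\mu(V_F\le s-\tau)\le\nu(F\le s)+4/k .
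\]
\end{prop}

\subsection{Encoding a slope at a given resolution}

We use the inequality of \citet{mcmullen} and \citet{vitale}: for every nonempty
finite set $\mathcal T\subset\R^n$,
\begin{equation}\label{eq:wills}
\int\max_{t\in\mathcal T}\varphi(\xi-t)\,d\xi
=\E\exp\max_{t\in\mathcal T}\Big(\ip tG-\tfrac12|t|^2\Big)
\le\exp\Big(\E\max_{t\in\mathcal T}\ip tG\Big).
\end{equation}

\begin{lemma}\label{lem:code}
For each integer $r\ge1$ there are Borel sets $\Omega_{i,r}\subset\R^{n+1}$ of
volume $1$, for $i\le N$, and a Borel map
$\hat a_r:\R^{n+1}\to\{a_1,\dots,a_N\}$ such that $|\hat a_r-a_i|\le2^{-r}$ on
$\Omega_{i,r}$ and, for every nonempty $I$,
\[
\vol\Big(\bigcup_{i\in I}\Omega_{i,r}\Big)\le2\exp\big(2^{r+1}B\,w(I)\big).
\]
\end{lemma}

\begin{proof}
Put $\kappa=2^{r+1}B$. For $(\xi,h)\in\R^n\times\R$, let $\hat a_r(\xi,h)$ be the
first $a_j$ minimizing $|\xi-\kappa a_j|$. If $\xi=\kappa a_i+G$ is decoded as
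$a_j$, then $\kappa|a_j-a_i|^2\le2\ip{a_j-a_i}G$. So by \eqref{eq:tail}, the
event $|\hat a_r-a_i|\le2B/\kappa=2^{-r}$ has probability at least $1/2$. Let
$p_i\le2\varphi(\cdot-\kappa a_i)$ be the density of $\xi$ conditioned on this
event, and set $\Omega_{i,r}=\{(\xi,h):0<h<p_i(\xi)\}$. The union over $I$ has
volume $\int\max_{i\in I}p_i$, and \eqref{eq:wills} applies.
\end{proof}

\subsection{The width of the nearly active slopes}

We now prove Proposition \ref{prop:comparison}. After shifting $F$, assume $s=0$.
Let $\mathcal G$ be the event in \eqref{eq:tail} for the vectors $a_i$ and
$a_i-a_j$, and put
\[
S=\{V_F\le-\tau\}\cap\mathcal G,\qquad T=\{F>0\}\cap\mathcal G .
\]
By \eqref{eq:convex}, $F\le-\tau$ on $S$. For $x\in S$ and $v>0$ let
$I_v(x)=\{i:f_i(x)\ge-v\}$. We claim that, whenever this set is nonempty,
\begin{equation}\label{eq:width}
w(I_v(x))\le3v/\delta .
\end{equation}

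Consider the seminorm $\|g\|=\max_{i,j\in I_v(x)}\ip{a_i-a_j}g$. We have
$F_\delta(x,g)\ge-v+\delta\|g\|/2$. Since $V_F(x)\le0$, it follows that
$\|G\|\le2v/\delta$ with probability at least $1/2$. The absolute value of a
standard normal variable has median greater than $2/3$, so
$|a_i-a_j|\le3v/\delta$ for $i,j\in I_v(x)$. By the Gaussian Poincar\'e
inequality, $\|G\|$ has standard deviation at most $3v/\delta$. A mean exceeds a
median by at most one standard deviation, so
$2w(I_v(x))=\E\|G\|\le5v/\delta$. This proves \eqref{eq:width}.

\subsection{Decomposing $S\times T$ into rectangles}

Let $\zeta=\tau/(4Q)$, and let $\mathcal Z$ be the set of integers in
$[-2B/\zeta-1,\,2B/\zeta]$. By \eqref{eq:sizes}, $|\mathcal Z|\le k$ and
$2B\,2^{-Q}\le\tau/2$.

A \emph{transcript} of length $q\le Q$ is a sequence
$\theta=(\omega_r,z_r)_{r\le q}$ in $\R^{n+1}\times\mathcal Z$. We integrate over
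transcripts using Lebesgue measure and counting measure. A transcript determines
the vectors
\[
\Delta_1=\hat a_1(\omega_1),\qquad
\Delta_r=\hat a_r(\omega_r)-\hat a_{r-1}(\omega_{r-1})\quad(2\le r\le q).
\]

For $y\in T$, let $i(y)$ be the first index attaining $F(y)$. Define
\[
T_\theta=\big\{y\in T:\ \omega_r\in\Omega_{i(y),r}\text{ and }
z_r=\lfloor\ip{\Delta_r}y/\zeta\rfloor\text{ for all }r\le q\big\}.
\]
These integer parts lie in $\mathcal Z$ because $y\in\mathcal G$. So for each
length $q$,
\begin{equation}\label{eq:bob}
\int\one_{T_\theta}(y)\,d\theta=1\qquad(y\in T).
\end{equation}
If $T_\theta$ is nonempty, then $|\Delta_q|\le3\cdot2^{-q}$ by Lemma
\ref{lem:code}.

For $x\in S$ define
\[
v_q(x,\theta)=\min\{-f_i(x):\ \omega_r\in\Omega_{i,r}\text{ for all }r\le q\}
\in[\tau,\infty],
\]
where the minimum is over $i$ and an empty minimum is $\infty$. Say that $\theta$
\emph{triggers} $x$ if
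\begin{equation}\label{eq:trigger}
\zeta z_q-\ip{\Delta_q}x\ge\frac{v_q(x,\theta)}{4Q}.
\end{equation}
Let $S_\theta$ be the set of $x\in S$ that are triggered by $\theta$ and by no
shorter prefix of $\theta$. We claim that
\begin{equation}\label{eq:partition}
\sum_{q=1}^Q\int_{\text{length }q}\one_{S_\theta}(x)\one_{T_\theta}(y)\,d\theta=1
\qquad(x\in S,\ y\in T).
\end{equation}

Fix $x$ and $y$, and write $i=i(y)$ and $v=-f_i(x)\ge\tau$. Draw
$\omega_1,\dots,\omega_Q$ independently and uniformly from
$\Omega_{i,1},\dots,\Omega_{i,Q}$, and set
$z_r=\lfloor\ip{\Delta_r}y/\zeta\rfloor$. The $q$th term of \eqref{eq:partition}
is the probability that the first prefix to trigger $x$ has length $q$. So it is
enough to show that some prefix always triggers $x$. Suppose none does. Since
$v_q\le v$, we get $\ip{\Delta_q}{y-x}<v/(4Q)+\zeta\le v/(2Q)$ for every $q$.
Summing over $q$ and using $x,y\in\mathcal G$,
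\[
\ip{a_i}{y-x}<\frac v2+\ip{a_i-\hat a_Q(\omega_Q)}{y-x}
\le\frac v2+2B\,2^{-Q}\le v .
\]
But $\ip{a_i}{y-x}=f_i(y)-f_i(x)>v$. This contradiction proves
\eqref{eq:partition}.

\subsection{Summing over the rectangles}

Split $S_\theta$ into sets $S_{\theta,j}$ according to the value of
\[
j=\min\Big\{k,\ \Big\lfloor\frac{2^qv_q(x,\theta)}{12Q\lambda}\Big\rfloor\Big\}.
\]
Since $v_q\ge\tau$, we have $j_0\le j\le k$. If $x\in S_{\theta,j}$ and
$y\in T_\theta$, then \eqref{eq:trigger} gives
$\ip{\Delta_q}{y-x}\ge v_q/(4Q)$. In particular $\Delta_q\ne0$, and
$\ip{\Delta_q/|\Delta_q|}{y-x}\ge j\lambda$. By Lemma \ref{lem:coupling},
\begin{equation}\label{eq:rectangle}
|\Pi(S_{\theta,j}\times T_\theta)|
\le e^{-j}\sqrt{\mu(S_{\theta,j})\,\nu(T_\theta)}.
\end{equation}

Next we show that for each $x\in S$, each length $q$ and each $j$,
\begin{equation}\label{eq:alice}
\int\one_{S_{\theta,j}}(x)\,d\theta\le(2k)^Qe^{j+1}.
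\end{equation}
There are at most $k^Q$ choices of the integers $z_r$. Suppose first that $j<k$.
Then $x\in S_{\theta,j}$ forces $v_q\le v\coloneqq12Q\lambda(j+1)2^{-q}$, so each
$\omega_r$ lies in $\bigcup_{i\in I_v(x)}\Omega_{i,r}$. By Lemma \ref{lem:code}
and \eqref{eq:width}, the possible $(\omega_1,\dots,\omega_q)$ have volume at
most
\[
\prod_{r\le q}2\exp\Big(2^{r+1}B\,\frac{3v}\delta\Big)
\le2^q\exp\Big(\frac{144BQ\lambda(j+1)}\delta\Big)=2^qe^{j+1}.
\]
If $j=k$, we use only that $v_q<\infty$. Then $(\omega_1,\dots,\omega_q)$ lies in
$\bigcup_i\prod_r\Omega_{i,r}$, which has volume at most $N\le e^k$. This proves
\eqref{eq:alice}.

Integrate \eqref{eq:partition} against the finite signed measure $\Pi$. Apply
\eqref{eq:rectangle}, and then the Cauchy--Schwarz inequality in $\theta$ with
\eqref{eq:bob} and \eqref{eq:alice}. For large $k$,
\[
|\Pi(S\times T)|\le Q\sum_{j\ge j_0}e^{-j}\big((2k)^Qe^{j+1}\big)^{1/2}
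\le5Q(2k)^{Q/2}e^{-2\ell^2}\le\frac1k .
\]
Finally, \eqref{eq:decay} with $j=0$ gives
\[
\mu(S)=\Pi(S\times T)+\Pi(S\times T^c)\le\frac1k+\frac{\mu(S)+\nu(T^c)}2 .
\]
Thus $\mu(S)\le\nu(T^c)+2/k$. Removing $\mathcal G$ from each side costs $1/k$,
which proves Proposition \ref{prop:comparison}. \qed

\section{Gaussian boundary estimates}\label{app:gaussian}

In this section $F=\max_if_i$ has at most $m$ terms $f_i(x)=\ip{a_i}x-b_i$, and
the $a_i$ are \emph{distinct unit vectors}. Fix $\eta\in[\delta,4\delta]$ and put
$\rho=3\eta\sqrt\ell$. By \eqref{eq:sizes}, both $\eta B$ and $\rho$ are smaller
than any given constant when $k$ is large.

\subsection{First-order estimates}

The first part of the next lemma is Nazarov's bound. We repeat its short proof
\citep{cck} because we also need the version for small offsets.

\begin{lemma}\label{lem:first}
(a) The density of $F(Y)$ at $t$ is at most $B$. It is at most $3$ if
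$b_i+t\le2$ for all $i$.

(b) $\Prob(|F(Y+\eta G)-F(Y)|>\rho)\le2/k$.
\end{lemma}

\begin{proof}
(a) The density is $\sum_i\varphi(b_i+t)\pi_i(t)$, where
$\pi_i(t)=\Prob(F(Y)=t\mid f_i(Y)=t)$. Moving along $a_i$ increases $f_i$ at
least as fast as any $f_j$, so $\pi_i$ is nondecreasing. With $\bar\Phi$ the
Gaussian tail function, it follows that
$\sum_i\pi_i(t)\bar\Phi(b_i+t)\le\Prob(F(Y)>t)\le1$. Also
$\varphi(z)\le(z_++1)\bar\Phi(z)$. So for every $z_0\ge0$ the density is at most
$z_0+1+\varphi(z_0)\,\#\{i:b_i+t>z_0\}$. Take $z_0=\sqrt{2\log m}$ or $z_0=2$.

(b) Let $Y_t=Y\cos t+G\sin t$ and $t_0=\arctan\eta$. Then
$F(Y_{t_0})-F(Y)=\int_0^{t_0}\ip{\nabla F(Y_t)}{\dot Y_t}\,dt$. For each $t$ the
integrand is standard normal, because $\dot Y_t$ is independent of $Y_t$. By
Jensen's inequality the integral is sub-Gaussian with parameter $t_0\le\eta$. Its
absolute value therefore exceeds $2\eta\sqrt\ell$ with probability at most
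$2/k^2$. Moreover $Y+\eta G=\sqrt{1+\eta^2}\,Y_{t_0}$. By \eqref{eq:tail},
$|F(Y+\eta G)-F(Y_{t_0})|\le\eta^2B\le\eta$ except with probability $1/k$.
\end{proof}

\subsection{The total measure of the ridges}

Let
$\mathcal H=\{y:|\ip{a_i\pm a_j}y|\le2B|a_i\pm a_j|\text{ for all }i,j
\text{ and both signs}\}$. For $i\ne j$ define the ridge
\[
R_{ij}(z)=\{y\in\mathcal H:f_i(y)=f_j(y)=F(y)=z\}.
\]
Let $y\sim N(0,\sigma^2I)$ with $\sigma\ge1$. Let $q_{ij}(z)$ be the joint
density of $(f_i(y),f_j(y))$ at $(z,z)$, multiplied by the conditional
probability that $y\in R_{ij}(z)$. We only use levels $z$ with $b_i+z\ge1$ for
all $i$. At such levels $R_{ij}(z)$ is empty if $a_j=-a_i$, and we then set
$q_{ij}(z)=0$.

\begin{lemma}\label{lem:ridge}
For all but finitely many $z$ with $\min_ib_i+z\ge1$,
\[
\sum_{i<j}|a_i-a_j|^2q_{ij}(z)\le72B^2 .
\]
\end{lemma}

\begin{proof}
Consider a nonempty ridge, and let $\vartheta$ be the angle between $a_i$ and
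$a_j$. The integral of the density of $y$ over the ridge is
$q_{ij}(z)\sin\vartheta$. On the ridge, the quantity
$b\coloneqq b_i+b_j+2z$ equals $\ip{a_i+a_j}y$, so $2\le b\le2B|a_i+a_j|$. Define
the wedge
\[
\{y+\alpha a_i+\beta a_j:\ y\in R_{ij}(z),\ 0<\alpha,\beta<1/b\}.
\]
The displacement $h=\alpha a_i+\beta a_j$ satisfies $0\le\ip yh\le1$ and
$|h|\le1$. So the density at $y+h$ is at least $e^{-3/2}$ times the density at
$y$. Since $\sin\vartheta=|a_i-a_j||a_i+a_j|/2$, the wedge has probability at
least
\[
e^{-3/2}\,\frac{\sin^2\vartheta}{b^2}\,q_{ij}(z)
\ge\frac{|a_i-a_j|^2q_{ij}(z)}{72B^2}.
\]

It remains to see that the wedges are disjoint up to null sets. The nearest point
to $y+h$ in $\{F\le z\}$ is $y$. So two wedges can meet only above points of
$R_{ij}(z)$ at which a third function $f_l$ equals $z$. If $a_l$ is not in the
span of $a_i$ and $a_j$, these points form a null subset of the ridge. Otherwise
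$a_l=\alpha a_i+\beta a_j$ with $\alpha+\beta\ne1$, since a line meets the unit
sphere at most twice. In that case $f_l=z$ on the ridge for only one value of
$z$.
\end{proof}

\subsection{A second-order estimate}

\begin{lemma}\label{lem:second}
For every $s\in\R$ and $\eta\in[\delta,4\delta]$,
\[
\Prob\big(F(Y)\le s<F_\eta(Y,G)\big)\le
\varepsilon_1\coloneqq C\big(\ell^{3/2}\delta^2L+\sqrt\ell\,\delta\big).
\]
\end{lemma}

\begin{proof}
Since $1/k\le\delta$, we may discard a bounded number of events of probability
$O(1/k)$.

\emph{Removing small offsets.} Let $F^{\rm lo}$ be the maximum over the indices
with $b_i+s\le2$, and let $F^{\rm hi}$ be the maximum over the rest. An empty
maximum is $-\infty$. By Lemma \ref{lem:first}(b), we may assume that each
nonempty maximum changes by at most $\rho$ between $Y$ and $Y\pm\eta G$. On the
event in the lemma we then have $F(Y)>s-\rho$ and $F(Y\pm\eta G)>s-2\rho$. By
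Lemma \ref{lem:first}(a), $\Prob(s-3\rho\le F^{\rm lo}(Y)\le s)\le9\rho$. Outside
this event, $F=F^{\rm hi}$ at all three points. So we may assume that $b_i+s>2$
for all $i$, and restrict attention to $F(Y)>s-\rho$.

\emph{Dyadic shells.} By Lemma \ref{lem:first}(a),
$\Prob(s-\eta^2B\le F(Y)\le s)\le\eta^2B^2$. The rest is covered by the $O(\ell)$
events
\[
E_v=\{s-2v\le F(Y)\le s-v,\ F_\eta(Y,G)>s\},\qquad
v=2^r\eta^2B\le\rho,\quad r=0,1,2,\dots
\]
Let $f(t)=F(Y+tG)$. This function is convex and piecewise linear, and $f'(0)$ is
standard normal. Let $E$ be the event that $|f'(0)|\le2\sqrt\ell$ and
$Y+tG\in\mathcal H$ for all $|t|\le1$. By \eqref{eq:tail}, $\Prob(E^c)=O(1/k)$.
It suffices to prove
\begin{equation}\label{eq:shell}
\Prob(E_v\cap E)\le C\sqrt\ell\,\eta^2B^2 .
\end{equation}

\emph{Finding a ridge on the line.} On $E_v$, either
$f(\eta)-f(0)-\eta f'(0)>v$, or the same holds with $G$ replaced by $-G$. By
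symmetry it is enough to treat the first case. Take any
$u\in(f'(0),f'(0)+v/\eta)$, and note that $|u|\le5\sqrt\ell$ on $E$. The function
$f(t)-ut$ is minimized at a breakpoint $t\in(0,\eta)$. Its minimum lies in
$[f(0)-v,f(0)]$, because $f(t)\ge f(0)+tf'(0)$.

Let $\mathsf N(u)$ count the triples $(t,i,j)$ with $0<t<\eta$ and $i\ne j$ such
that, for some $z$,
\[
Y+tG\in R_{ij}(z),\qquad|z-ut-s|\le3v,\qquad\ip{a_i}G\le u\le\ip{a_j}G .
\]
We have shown that $\mathsf N(u)\ge1$ on an interval of length $v/\eta$. Hence
\begin{equation}\label{eq:count}
\Prob(E_v\cap E)\le\frac{2\eta}v\int_{|u|\le5\sqrt\ell}\E\,\mathsf N(u)\,du .
\end{equation}
All levels that occur satisfy $|z-s|\le5\rho\le1$, so $b_i+z\ge1$.

\emph{Counting the crossings.} Fix $i\ne j$, and put $h=a_j-a_i$ and
$\bar a=(a_i+a_j)/2$. Condition on $Y+tG=y\in\mathcal H$. Then $G$ is Gaussian
with mean $ty/(1+t^2)$ and covariance $I/(1+t^2)$. As $2\eta B\le1$, the
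conditional second moment of $\ip hG$ is at most $2|h|^2$. We claim that
\begin{equation}\label{eq:slope}
\E\big[\,|\ip hG|\,\one\{\ip{a_i}G\le u\le\ip{a_j}G\}\ \big|\ Y+tG=y\big]
\le2|h|^2 .
\end{equation}
If $|h|\ge1$, drop the indicator. If $|h|<1$, the indicator confines
$\ip{\bar a}G$ to an interval of length $|\ip hG|$. Since $\bar a\perp h$ and
$|\bar a|^2\ge3/4$, the variable $\ip{\bar a}G$ is conditionally independent of
$\ip hG$ and has density at most $1$. This proves \eqref{eq:slope}.

The crossing time for the pair $(i,j)$ is the zero of the affine function
$t\mapsto(f_j-f_i)(Y+tG)$, whose slope is $\ip hG$. We apply the Kac--Rice
formula, which here is the change of variables from $\ip hY$ to that zero. With
$q_{ij}$ computed at $\sigma^2=1+t^2$, \eqref{eq:slope} and Lemma \ref{lem:ridge}
give
\[
\E\,\mathsf N(u)\le\int_0^\eta\int_{|z-ut-s|\le3v}
\sum_{i\ne j}2|a_i-a_j|^2q_{ij}(z)\,dz\,dt\le C\eta vB^2 .
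\]
Substituting this in \eqref{eq:count} proves \eqref{eq:shell}.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

After deleting redundant constraints, write $K=\{F\le0\}$ with $F$ as in Appendix
\ref{app:gaussian}. Let $X\sim\mu\in\M_D$ be independent of all the Gaussian
vectors. Put
\[
P(s)=\gamma(F\le s),\qquad V=V_F(X),\qquad
\varepsilon_2=B\tau+2(Q+1)\varepsilon_1+4/k .
\]
Proposition \ref{prop:comparison} with $\nu=\gamma$, together with Lemma
\ref{lem:first}(a), gives
\begin{equation}\label{eq:V}
\Prob(V\le s)\le P(s)+\varepsilon_2\qquad(s\in\R).
\end{equation}

\subsection{Exchanging the two measures}

Define the random function $Z(x)=\max_{l\le Q}F_{2\delta}(x,G_l)$. It is a
maximum of at most $Qm^2$ affine functions with slopes $(a_i+a_j)/2$, so it is
admissible. Apply Proposition \ref{prop:comparison} to each realization of $Z$,
with $\gamma$ as the first measure and $\mu$ as the second. Averaging gives
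\[
\Prob(Z(X)\le s)\ge\Prob(V_Z(Y)\le s-\tau)-4/k .
\]
The point $y\pm\delta g'\pm2\delta G_l$ is the midpoint of $y\pm2\delta g'$ and
$y\pm4\delta G_l$. So by convexity,
\[
Z_\delta(y,g')\le\tfrac12F_{2\delta}(y,g')
+\tfrac12\max_{l\le Q}F_{4\delta}(y,G_l).
\]
Lemma \ref{lem:second} now gives
$\Prob(F(Y)\le t<Z_\delta(Y,G'))\le(Q+1)\varepsilon_1$ for every $t$. If
$V_Z(y)>t$, then $Z_\delta(y,G')>t$ with probability at least $1/2$ over $G'$.
Hence $\Prob(V_Z(Y)\le t)\ge P(t)-2(Q+1)\varepsilon_1$. Taking $t=s-\tau$, we
obtain
\begin{equation}\label{eq:Z}
\Prob(Z(X)\le s)\ge P(s)-\varepsilon_2\qquad(s\in\R).
\end{equation}
Since $F\le Z$, this already proves $\mu(K)\ge\gamma(K)-\varepsilon_2$.

\subsection{Bounding the mass of the corners}

Except with probability $2^{-Q}\le1/k$, some $l\le Q$ has $F_\delta(X,G_l)\ge V$.
In that case \eqref{eq:convex} gives
\begin{equation}\label{eq:double}
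Z(X)\ge2V-F(X)\ge V .
\end{equation}
Combining this with \eqref{eq:V} and \eqref{eq:Z}, for every $s$,
\[
\Prob(V\le s<Z(X))\le\Prob(V\le s)-\Prob(Z(X)\le s)+1/k\le3\varepsilon_2 .
\]
By \eqref{eq:tail} and \eqref{eq:sizes}, $V_F\le F+\delta B\le F+1$ everywhere.
Suppose that $X\in K$ and that \eqref{eq:double} holds. Then either $V\le\tau$,
or $\tau<V\le1$ and $Z(X)\ge2V$. In the second case $V\le2^r\tau<Z(X)$ for some
integer $1\le r\le Q$. Therefore
\[
\mu(K)\le\Prob(V\le\tau)+3Q\varepsilon_2+1/k\le\gamma(K)+C\ell\varepsilon_2 .
\]

Finally, by \eqref{eq:sizes} and $L=\log m+\ell$,
\[
\ell\varepsilon_2\le C\Big(\ell^{15/2}\frac{L^2}k+\ell^5\sqrt{\frac Lk}\Big)
\le C\ell^8\Big(\frac{\log^2m}k+\sqrt{\frac{\log m}k}\Big).
\]
This proves Theorem \ref{thm:upper}. \qed

\section{Proof of Theorem \ref{thm:lower} and Corollary \ref{cor:cube}}
\label{app:lower}

The parameters of Appendix \ref{app:coupling} are no longer in force. By
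monotonicity in $D$, we may assume that $D$ exceeds a large absolute constant.

\subsection{From one block to a product}

For a lattice $\Gamma\subset\R^d$, let
$\Gamma^*=\{\xi:\ip\xi x\in2\pi\mathbb Z\text{ for all }x\in\Gamma\}$. Call
$\Gamma$ \emph{fine} if
$\sum_{\xi\in\Gamma^*\setminus\{0\}}e^{-|\xi|^2/4}\le e^{-4D}$. For $u$ uniform
on $\R^d/\Gamma$, let $\nu_u$ be the measure with mass $\covol(\Gamma)\varphi(x)$
at each $x\in\Gamma+u$. Then $\E\nu_u=\gamma$.

\begin{lemma}\label{lem:block}
Let $\Gamma$ be fine, $0<\alpha\le1$ and $e^{-D}\le\beta\le1/2$. Suppose that
$N$-polytopes $K_u\subseteq\R^d$, depending measurably on $u$, satisfy
\[
\E\,\nu_u(K_u)\ge1-\beta,\qquad\E\,\gamma(K_u)\le1-(1+\alpha)\beta .
\]
Then some product $K$ of $M=\lfloor1/\beta\rfloor$ of them, which is an
$MN$-polytope, satisfies
\[
\sup_{\mu\in\M_D}\mu(K)\ge\gamma(K)+\alpha/12-e^{-D}.
\]
\end{lemma}

\begin{proof}
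Take independent shifts $u_1,\dots,u_M$, and put $K=\prod_lK_{u_l}$ and
$\nu=\bigotimes_l\nu_{u_l}$. Then
\[
\E[\nu(K)-\gamma(K)]\ge(1-\beta)^M\big(1-(1-\alpha\beta)^M\big)
\ge\tfrac14(1-e^{-\alpha/2})\ge\alpha/12 .
\]
Fix shifts for which $\nu(K)\ge\gamma(K)+\alpha/12$.

In \eqref{eq:duality} it suffices to consider $p\ge\one_K$ with
$\int p\,d\gamma\le1$. Hypercontractivity, $\|p\|_4\le3^{D/2}\|p\|_2$, together
with H\"older's inequality gives $\|p\|_2\le3^D\|p\|_1\le3^D$. The projection of
$e^{i\ip\xi\cdot}$ onto the polynomials of degree at most $D$ has squared norm
\[
e^{-|\xi|^2}\sum_{j\le D}\frac{|\xi|^{2j}}{j!}\le2^De^{-|\xi|^2/2}.
\]
Poisson summation for the Schwartz function $p\varphi$ therefore yields
\[
\Big|\int p\,d\nu-\int p\,d\gamma\Big|
\le(3\sqrt2)^D\sum_{\xi\in(\Gamma^*)^M\setminus\{0\}}e^{-|\xi|^2/4}
\le(3\sqrt2)^D\big((1+e^{-4D})^M-1\big)\le e^{-D},
\]
where the last step uses $M\le e^D$. So $\int p\,d\gamma\ge\nu(K)-e^{-D}$, and
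\eqref{eq:duality} finishes the proof.
\end{proof}

\subsection{The square-root term}

Take $d=1$ and $\Gamma=h\mathbb Z$ with $h=D^{-1/2}$. This lattice is fine. Let
$1/\beta=\min\{m,\lfloor e^D\rfloor\}$, and choose $R\ge0$ with
$\gamma((R,\infty))=\beta$. Let $K_u=(-\infty,x_u]$, where $x_u$ is the largest
point of $\Gamma+u$ not exceeding $R$. Then $\E\nu_u(K_u)=1-\beta$. Since $x_u$
is uniform on $(R-h,R]$,
\[
\E\,\gamma(K_u^c)\ge\beta+\tfrac12\gamma\big((R-h/2,R]\big)
\ge\beta+ch\varphi(R)\ge\big(1+ch\sqrt{\log(1/\beta)}\big)\beta .
\]
Lemma \ref{lem:block} gives $\bias(m,D)\ge c\min\{1,\sqrt{\log m/D}\}$.

\subsection{The quadratic term}

Let $d=\lfloor\min\{\log m/\log D,\sqrt D\}\rfloor$. If $d<2\log D$, then
$\log m\le3\log^2D$ and the square-root term dominates. So assume $d\ge2\log D$.

\emph{The lattice.} The mean value theorem of \citet{siegel} implies the
following. For $d\ge2$, a continuous integrable function $f\ge0$ on $\R^d$, and
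$v>0$, some lattice of covolume $v$ has $\sum_{\xi\ne0}f(\xi)\le v^{-1}\int f$.
Apply this with $f(\xi)=\min\{1,e^{4D-|\xi|^2/4}\}$ and $v=2\int f$, and take the
resulting lattice as $\Gamma^*$. The sum is less than $1$, so the minimum in each
term is attained by the exponential. Hence $\Gamma$ is fine. Also
$f(\xi)\le\exp\big(\frac dD(4D-|\xi|^2/4)\big)$, so $\int f\le(CD/d)^{d/2}$ and
\[
\covol(\Gamma)=(2\pi)^d/v\ge(cd/D)^{d/2}.
\]

\emph{The polytope.} For a small absolute constant $c_1$, put
\[
\alpha=c_1d^2/D,\qquad a=2\alpha/d,\qquad r=\sqrt{1-a},\qquad R=2\sqrt d,\qquad
\beta=\gamma(|x|>R).
\]
Then $e^{-3d}\le\beta\le1/4$ and $1/D\le a\le1/2$. Choose a $\sqrt a$-net of the
unit sphere with $N\le(3/\sqrt a)^d$ points. Every unit vector has inner product
at least $1-a/2\ge r$ with some net point. For each net point $\theta$, consider
the cap
\[
\{x:|x|\le R,\ \ip\theta x>r^2R\}.
\]
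Let $K_u$ be the intersection of the halfspaces $\{\ip\theta x\le r^2R\}$ over
those $\theta$ whose cap contains no point of $\Gamma+u$. Then $K_u$ contains
every point of $\Gamma+u$ in the ball of radius $R$. So
$\E\nu_u(K_u)\ge1-\beta$.

\emph{Its Gaussian measure.} Each cap lies in a ball of radius
$R\sqrt{1-r^4}\le4\sqrt\alpha$. For small $c_1$, it therefore meets $\Gamma+u$
with probability at most
\[
\frac{(C\alpha/d)^{d/2}}{\covol(\Gamma)}\le(Cc_1)^{d/2}\le e^{-d}\le\alpha/3 .
\]
A fixed point $x$ with $|x|>rR$ has $\ip\theta x>r^2R$ for some net point
$\theta$. So it lies outside $K_u$ with probability at least $1-\alpha/3$. By
scaling,
\[
\gamma(|x|>rR)\ge r^de^{aR^2/2}\beta\ge e^{ad}\beta\ge(1+2\alpha)\beta .
\]
Thus $\E\gamma(K_u^c)\ge(1-\alpha/3)(1+2\alpha)\beta\ge(1+\alpha)\beta$.

Lemma \ref{lem:block} applies, and $MN\le(3e^3\sqrt D)^d\le D^d\le m$. We conclude
that
\[
\bias(m,D)\ge\frac\alpha{12}-e^{-D}
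\ge c\min\Big\{1,\frac{\log^2m}{D\log^2D}\Big\}.
\]
Together with the square-root term, this proves Theorem \ref{thm:lower}. \qed

\subsection{Passing to the hypercube}

Let $K\subseteq\R^n$ be the polytope constructed above, and put
$\kappa=\sup_{\mu\in\M_D}\mu(K)-\gamma(K)$. Note that $K$ has nonempty interior.
Split $nt$ uniform signs into $n$ blocks of size $t$, and let $S_t\in\R^n$ be the
vector of block sums divided by $\sqrt t$. The event $\{S_t\in K\}$ is an
$m$-polytope in the signs.

Suppose that for every $t$, no $D$-wise independent distribution raises its
probability by more than $\kappa/2$. Linear programming duality on the cube,
followed by symmetrization within blocks, gives polynomials $p_t$ of degree at
most $D$ such that
\[
p_t(S_t)\ge\one_K(S_t)\ \text{ always},\qquad
\E\,p_t(S_t)\le\Prob(S_t\in K)+\kappa/2 .
\]
As $t\to\infty$, the law and the moments of $S_t$ converge to those of $\gamma$,
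and its support becomes dense. The coefficients of $p_t$ are bounded: otherwise a
normalized subsequence would converge to a nonzero nonnegative polynomial with
Gaussian mean zero. A subsequential limit $p$ is nonnegative and is at least $1$
on the interior of $K$, hence on $K$. It also satisfies
$\int p\,d\gamma\le\gamma(K)+\kappa/2$. This contradicts \eqref{eq:duality} and
proves Corollary \ref{cor:cube}. \qed

\end{document}
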